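\documentclass[11pt]{amsart}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage[linktocpage]{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Hy}{\mathbb{H}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
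\DeclareMathOperator{\Hess}{Hess}

\title{Counterexamples to the Ballmann--Buyalo closing conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Ballmann and Buyalo conjectured that a discrete group with full limit set on a locally compact CAT(0) space contains a rank-1 isometry as soon as the space contains a rank-1 geodesic. We disprove this with two examples. The first is a geodesically complete 2-complex of equilateral triangles, with a free group that has no finite orbit at infinity. The second is a homogeneous Hadamard 5-manifold, with an explicit free group on two generators. Thus rank rigidity fails for discrete groups with full limit set.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a complete, locally compact CAT(0) space. A bi-infinite geodesic of $X$ has \textit{rank 1} if it does not bound a flat half-plane, and a \textit{rank-1 isometry} is a hyperbolic isometry with such an axis. The \textit{limit set} $\Lambda(\Gamma)$ of a group $\Gamma\leq\Isom(X)$ is the set of accumulation points of an orbit in the visual boundary $\partial X$. We call it \textit{full} if it equals $\partial X$. This article asks whether a discrete group which reaches every point at infinity must also detect the rank-1 geodesics of $X$. Ballmann--Buyalo \cite{BB08} predicted that it must; we give the statement in the form recorded in \cite[\S1.1]{Sta}.

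\begin{conjecture}[Closing Lemma]\label{closing}
Suppose $\Gamma$ acts properly discontinuously on $X$ by isometries, with full limit set. If $X$ contains a rank-1 geodesic, then $\Gamma$ contains a rank-1 isometry.
\end{conjecture}

This is one half of their rank-rigidity conjecture. The other half, Diameter Rigidity, predicts under the same hypothesis on $\Gamma$ that a geodesically complete $X$ with no rank-1 geodesic is a product, a symmetric space or a Euclidean building. The model for both is the theorem of Ballmann \cite{Bal85} and Burns--Spatzier \cite{BS87} on manifolds of finite volume.

Conjecture \ref{closing} holds when $\Gamma$ satisfies the duality condition, and in particular for manifolds of finite volume \cite[Chapter III]{Bal95}. For cocompact $\Gamma$ it was proved for piecewise smooth 2-complexes by Ballmann--Brin \cite{BaBr95}, for cube complexes by Caprace--Sageev \cite{CS11}, and for spaces without 3-flats by Stadler \cite{Sta}. Bregman \cite{Bre} extended cubical rank rigidity to cocompact groups of isometries which need not preserve the cubes. For cubical actions, cocompactness is not needed:

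\begin{thm}[Caprace--Sageev {\cite[Theorem A]{CS11}}]\label{CS}
Let $X$ be a finite-dimensional CAT(0) cube complex, and suppose $\Gamma\leq\Aut(X)$ fixes no point of $X\cup\partial X$. Then there is a convex invariant subcomplex $Y$ such that either $Y$ is a product of two unbounded subcomplexes, or some element of $\Gamma$ acts on $Y$ as a contracting (hence rank-1) isometry.
\end{thm}

To see what can go wrong with triangles in place of cubes, consider the incidence graph of an affine plane, with edges of length $\pi/3$. Any two points of the plane are at distance $2\pi/3$ in this graph, while two parallel lines are at distance $4\pi/3$. If the graph occurs as a vertex link, its parallel lines produce rank-1 geodesics. If the pattern of points persists at infinity, it produces an invariant set of small Tits diameter, and such a set is incompatible with rank-1 isometries. Our main theorem states that both can happen under a discrete group with full limit set.

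\begin{maintheorem}\label{main1}
There exist a 2-dimensional simplicial complex $X$, made of unit equilateral triangles with every edge in two or three triangles, and a free group $\Gamma\leq\Aut(X)$ such that
\begin{enumerate}
\item $X$ is locally finite, CAT(0) and geodesically complete, and contains a rank-1 geodesic;
\item $\Gamma$ acts freely and properly discontinuously, has full limit set, and has no finite orbit in $\partial X$;
\item no isometry of $X$ has rank 1.
\end{enumerate}
In particular, Conjecture \ref{closing} is false.
\end{maintheorem}

The group in Theorem \ref{main1} is infinitely generated, and the space is singular. Our second example shows that the conjecture cannot be saved by asking for finite generation and smoothness. Here the group does fix a point at infinity.

\begin{maintheorem}\label{main2}
There exist a homogeneous 5-dimensional Hadamard manifold $X$ and a free group $\Gamma\leq\Isom(X)$ on two generators such that
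\begin{enumerate}
\item an open dense set of unit vectors of $X$ are tangent to rank-1 geodesics;
\item $\Gamma$ acts freely and properly discontinuously, and has full limit set;
\item no isometry of $X$ has rank 1.
\end{enumerate}
\end{maintheorem}

\begin{maincorollary}[Failure of rank rigidity]\label{main3}
In both theorems, $X$ is not a non-trivial product, a higher rank symmetric space or a Euclidean building of dimension at least 2. Yet $\Gamma$ contains no rank-1 isometry, and preserves no non-empty proper closed convex subset. Thus rank rigidity fails for discrete groups with full limit set, and Theorem \ref{CS} does not extend to 2-complexes of equilateral triangles.
\end{maincorollary}

Neither action is cocompact. We do not settle the cocompact form of rank rigidity, which is the one stated in \cite{Bre} and \cite{CS11}, and our examples do not bear on Diameter Rigidity.

The complex of Theorem \ref{main1} is a \textit{membrane} in the building of $\PGL_3(\Q_2)$. Membranes on finitely many points were introduced by Keel--Tevelev \cite{KT06}, following Faltings. They are studied as tropical linear spaces in \cite{JSY07, Hir19}, and are related to CAT(0) planar graphs in \cite{EL}. The pattern at infinity described above is akin to the exceptional case in Ricks's analysis of 1-dimensional Tits boundaries \cite{Ric}. To build the group we follow a scheme of Dey--Hurtado \cite{DH}, who obtain discrete groups with full limit set in a Furstenberg boundary by adding one generator at a time while keeping the limit set of dimension less than 1. In our setting the space grows with the group, and the limit set in the projective plane must stay out of a fixed open set. The main additional difficulty is that the saddle points of the generators, and not only their attracting and repelling points, have to be built into the space.

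\textbf{Outline:} In \S2 we recall the facts we need about rank-1 geodesics and isolate an obstruction to rank-1 isometries. Membranes and their CAT(0) geometry are the subject of \S3. The inductive step in the construction of the group occupies \S4. In \S5 we prove Theorem \ref{main1} and deduce Corollary \ref{main3}. The Riemannian example is given in \S6, which depends only on \S2.

\section{Background on rank-1 geodesics}
We give $\overline X=X\cup\partial X$ the cone topology, and write $d_T$ for the Tits length metric on $\partial X$. The limit set of a group is closed and invariant, and closed $d_T$-balls of radius less than $\pi$ are closed in the cone topology \cite[II.9]{BH99}. We use three standard facts.

\begin{proposition}\label{facts}
Let $c$ be a rank-1 geodesic of $X$, and let $f$ be a rank-1 isometry with attracting point $f^+\in\partial X$.
\begin{enumerate}
\item The endpoints of $c$ are at Tits distance greater than $\pi$ \cite[II.9.21]{BH99}.
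\item The endpoints of $c$ have neighborhoods $U,V$ in $\overline X$ such that all geodesics from $U$ to $V$ meet a fixed bounded set \cite[Lemma III.3.1]{Bal95}.
\item Every point of $\partial X\setminus\{f^+\}$ is joined to $f^+$ by a rank-1 geodesic \cite[Lemma III.3.3]{Bal95}.
\end{enumerate}
\end{proposition}

Both of our examples rest on the following obstruction. The argument is of the kind used in \cite{BB08}.

\begin{lemma}\label{obstruction}
Suppose $\Gamma\leq\Isom(X)$ has full limit set and preserves a closed set $A\subset\partial X$ which has at least two points and finite Tits diameter. Then no isometry of $X$ has rank 1.
\end{lemma}
\begin{proof}
Suppose $f\in\Isom(X)$ has rank 1. By parts (1) and (3) of Proposition \ref{facts}, $f^+$ is at Tits distance greater than $\pi$ from every other point. As $d_T$ is a length metric, these distances are infinite. Hence $f^+\notin A$.

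Fix $o\in X$ and choose $\gamma_n\in\Gamma$ with $\gamma_no\to f^+$. Passing to a subsequence, assume $\gamma_n^{-1}o\to\eta\in\partial X$. Choose $a\in A\setminus\{\eta\}$, and pass to a further subsequence so that $\gamma_na\to a'\in A$. Then $a'$ is joined to $f^+$ by a rank-1 geodesic. By part (2), the rays from $\gamma_no$ to $\gamma_na$ all pass within a bounded distance of $o$. So the points $\gamma_n^{-1}o$ lie within a bounded distance of the ray from $o$ to $a$. This gives $\eta=a$, a contradiction.
\end{proof}

\section{Membranes in a Euclidean building}
Let $\Pp$ be the projective plane of $\Q_2^3$. In \S\S3--5 a \textit{lattice} is a free $\Z_2$-submodule of $\Q_2^3$ of rank 3. The vertices of the building $\Delta$ of $\PGL_3(\Q_2)$ are the homothety classes $[L]$ of lattices. The neighbors of $[L]$ are the classes $[L']$ with $2L\subsetneq L'\subsetneq L$, and the link of $[L]$ is thereby identified with the incidence graph of the finite projective plane $\Pp(L/2L)$. With unit equilateral triangles, $\Delta$ is CAT(0). Each basis $v_1,v_2,v_3$ determines an \textit{apartment}, a convex flat plane whose vertices are the classes of the lattices $\langle 2^{a_1}v_1,2^{a_2}v_2,2^{a_3}v_3\rangle$, $a_l\in\Z$.

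\begin{definition}
Let $M\subset\Pp$ be compact and not contained in a line. An \textit{$M$-vector} is a non-zero vector representing a point of $M$, and an \textit{$M$-lattice} is a lattice generated by $M$-vectors. The \textit{membrane} $X(M)$ is the full subcomplex of $\Delta$ spanned by the classes of $M$-lattices, with its own path metric.
\end{definition}

Sums and multiples of $M$-lattices are $M$-lattices, and the stabilizer of $M$ in $\PGL_3(\Q_2)$ acts on $X(M)$. An apartment given by a basis of $M$-vectors will be called an \textit{$M$-apartment}. It lies in $X(M)$, and it is isometrically embedded there because the inclusion $X(M)\to\Delta$ is 1-Lipschitz.

For an $M$-lattice $L$, let $M_L\subset\Pp(L/2L)$ be the set of reductions of the $M$-vectors in $L\setminus2L$. It is not contained in a line. A \textit{secant} of $M_L$ is a line through two of its points.

\begin{lemma}\label{links}
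The link of $[L]$ in $X(M)$ is the incidence graph of the points and secants of $M_L$. Every edge of $X(M)$ lies in two or three triangles, and every simplex lies in an $M$-apartment.
\end{lemma}
\begin{proof}
Let $2L\subset L'\subset L$. If $L'$ is an $M$-lattice, then $L'/2L$ is spanned by points of $M_L$. The converse holds because $2L$ is an $M$-lattice. This describes the link. Each of its vertices has degree 2 or 3, since $M_L$ contains three non-collinear points.

A triangle at $[L]$ is given by a point $x\in M_L$ and a secant $\ell$ through it. Choose $M$-vectors $v_1,v_2,v_3\in L$ which reduce to $x$, to a second point of $M_L$ on $\ell$, and to a point of $M_L$ off $\ell$. They form a basis of $L$, and its apartment contains the triangle.
\end{proof}

\begin{proposition}\label{cat0}
The membrane $X(M)$ is a locally finite, geodesically complete CAT(0) complex. The union of the boundaries of the $M$-apartments is dense in $\partial X(M)$.
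\end{proposition}
\begin{proof}
The links are finite graphs of girth at least 6, so $X(M)$ is locally CAT(0) \cite[II.5.6]{BH99}. We show that it is connected and simply connected. Fix an $M$-lattice $L^0$, and represent each vertex by the lattice $L$ with $L\subset L^0$ and $L\not\subset2L^0$. For $n\geq0$ set $L_n=L+2^nL^0$. These are $M$-lattices, and $2L_n\subset L_{n+1}\subset L_n$. So they trace an edge path from $L_0=L^0$ to $L$.

Suppose $L$ and $L'$ represent adjacent vertices. Rescale $L'$ to a lattice $L''$ between $2L$ and $L$. Either $L''\not\subset2L^0$ and $L'=L''$, or $L''\subset 2L^0$ and $L'=2^{-1}L''$. So after exchanging names if necessary, $2L\subset L'\subset L$. Then
\[L_n\supset L'_n\supset L'_{n+1}\supset 2L_n\qquad\text{and}\qquad L_n\supset L_{n+1}\supset L'_{n+1}\supset 2L_n.\]
Hence the square $[L_n],[L'_n],[L'_{n+1}],[L_{n+1}]$ is filled by two possibly degenerate triangles. The images of an edge loop under the maps $[L]\mapsto[L_n]$ are therefore all homotopic. The image is constant for $n=0$, and is the given loop for large $n$. Thus $X(M)$ is CAT(0).

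A geodesic segment ends with a subsegment lying in one simplex, hence in an $M$-apartment. Continuing in a straight line within this apartment gives a local geodesic, and so a geodesic ray, whose endpoint lies in the boundary of the apartment. This proves geodesic completeness. Applied to long initial segments of a given ray, it also proves density.
\end{proof}

The next two lemmas record the different roles played by the lines and the points of the links.

\begin{lemma}\label{gate}
If two secants of some $M_L$ have no common point in $M_L$, then $X(M)$ contains a rank-1 geodesic.
\end{lemma}
\begin{proof}
The two secants are at distance at least $4\pi/3$ in the link of $[L]$. The corresponding edges form a geodesic segment, which extends to a bi-infinite geodesic. A flat half-plane along it would give a path of length $\pi$ in the link joining the two secants.
\end{proof}

\begin{example}\label{frame}
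Let $\Phi\subset\Pp$ consist of the four points $[e_1],[e_2],[e_3],[e_1+e_2+e_3]$. Let $W\subset\Pp$ be the set of points with the same reduction mod 2 as some point of $\Phi$; it is open and closed. If $\Phi\subset M\subset W$ and $L=\Z_2^3$, then $M_L$ is the affine plane with four points. The secant through $[e_1],[e_2]$ is parallel to the secant through the other two points, so $X(M)$ contains a rank-1 geodesic.
\end{example}

\begin{lemma}\label{points}
There is a closed set $A\subset\partial X(M)$, invariant under the stabilizer of $M$, which has at least three points and Tits diameter at most $\pi$.
\end{lemma}
\begin{proof}
For an $M$-lattice $L$ and an $M$-vector $v$, consider the vertices $[L+2^{-n}\Z_2v]$, $n\geq0$. If $v\in L\setminus2L$, we can complete $v$ to a basis of $L$ by $M$-vectors, so these are the successive vertices of a ray in an $M$-apartment. Rescaling $v$ or $L$ only shifts the index $n$. If $2L\subset L'\subset L$, then
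\[2(L+2^{-n}\Z_2v)\subset L'+2^{-n}\Z_2v\subset L+2^{-n}\Z_2v,\]
so the sequences for $L$ and $L'$ remain within distance 1. Since $X(M)$ is connected, the endpoint $\iota([v])$ of the ray depends only on $[v]$.

The map $\iota\colon M\to\partial X(M)$ is equivariant. It is continuous, since vectors of $L\setminus2L$ which agree modulo $2^nL$ give the same first $n$ steps. So $A=\iota(M)$ is closed and invariant. The three vectors of a basis of $M$-vectors give three distinct points on the boundary of its apartment. Any two points of $M$ belong to such a basis, which gives the bound on the diameter.
\end{proof}

Finally, we give a criterion for a group to have full limit set.

\begin{lemma}\label{full}
Let $\Gamma\leq\PGL_3(\Q_2)$ preserve $M$. Suppose that for all open sets $V_1,V_2,V_3\subset\Pp$ meeting $M$ and all integers $i,j\geq1$, some $g\in\Gamma$ has the form $\diag(2^{-Ni},1,2^{Nj})$, $N\geq1$, in a basis of $M$-vectors representing points of $V_1,V_2,V_3$. Then $\Gamma$ has full limit set in $\partial X(M)$.
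\end{lemma}
\begin{proof}
Let $v_1,v_2,v_3$ be a basis of $M$-vectors, and put $L_n=\langle2^{-ni}v_1,v_2,2^{nj}v_3\rangle$. Let $\rho$ be the ray through the vertices $[L_n]$, $n\geq 0$. As $i,j$ and the order of the basis vary, the endpoints of these rays are dense in the boundary of the apartment. By Proposition \ref{cat0}, it suffices to show that $\rho(\infty)\in\Lambda(\Gamma)$.

Fix $n$. Taking the $V_l$ to be small neighborhoods of the $[v_l]$, we obtain an element $g$ whose eigenbasis can be scaled to satisfy $v'_l-v_l\in2^{n(i+j)+1}L_0$. By Nakayama's lemma, replacing the $v_l$ by the $v'_l$ changes neither $L_0$ nor $L_n$. So the ray $\rho'$ defined by the $v_l'$ agrees with $\rho$ from $[L_0]$ to $[L_n]$. It contains the points $g^k[L_0]$, $k\geq0$, so $\rho'(\infty)\in\Lambda(\Gamma)$. Now let $n\to\infty$.
\end{proof}

\section{Adding a generator}
We need a discrete group which satisfies the hypothesis of Lemma \ref{full} for a set $M$ with $\Phi\subset M\subset W$. In this section we show how to meet one of the countably many requirements of that lemma without leaving $W$.

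\subsection{Contraction in the projective plane}
Give $\Q_2^3$, its dual and its exterior square the maximum norm, and give linear maps the operator norm. Then $d([v],[w])=\|v\wedge w\|/(\|v\|\|w\|)$ is an ultrametric on $\Pp$ of diameter 1. We give $\Pp$ its $\PGL_3(\Z_2)$-invariant probability measure. For $\gamma\in\PGL_3(\Q_2)$ and $z=[v]$, define numbers in $(0,1]$ by
\[\delta(\gamma)=\frac{\|\wedge^2\gamma\|}{\|\gamma\|^2},\qquad \nu(\gamma,z)=\frac{\|\gamma v\|}{\|\gamma\|\,\|v\|}.\]
The ultrametric inequality shows that $\nu(\gamma,z')=\nu(\gamma,z)$ whenever $d(z,z')<\nu(\gamma,z)$. From the definitions,
\begin{equation}\label{lip}
d(\gamma z,\gamma z')\leq\frac{\delta(\gamma)}{\nu(\gamma,z)\,\nu(\gamma,z')}\,d(z,z').
\end{equation}
For each $\gamma$ choose a coordinate point $e\in\{[e_1],[e_2],[e_3]\}$ with $\nu(\gamma,e)=1$, and put $x_\gamma=\gamma e$. Then \eqref{lip} gives
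\begin{equation}\label{attract}
d(\gamma z,x_\gamma)\leq\delta(\gamma)/\nu(\gamma,z).
\end{equation}
If $w=s_1\cdots s_r$ and $\nu_l=\nu(s_l,s_{l+1}\cdots s_rz)$, then $\|wv\|=\|v\|\prod\nu_l\|s_l\|$. Since operator norms are submultiplicative,
\begin{equation}\label{product}
\nu(w,z)\geq\prod_l\nu_l,\qquad\delta(w)\leq\prod_l\frac{\delta(s_l)}{\nu_l^2}.
\end{equation}

Call a set \textit{thin} if it can be covered by countably many balls with arbitrarily small total radius. Thin sets are stable under countable unions and projective transformations. The lines belonging to a ball of radius $\rho$ in the dual plane sweep out a subset of $\Pp$ of measure $O(\rho)$. Therefore a thin set of lines sweeps out a null set, and dually, almost every line misses a given thin set of points.

\begin{lemma}\label{thin}
Let $\Gamma\leq\PGL_3(\Q_2)$ be finitely generated, with $\sum_{\gamma\in\Gamma}\delta(\gamma)<\infty$.
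\begin{enumerate}
\item The set $\Theta(\Gamma)$ of limits of sequences $x_{\gamma_n}$, with the $\gamma_n\in\Gamma$ distinct, is thin.
\item For almost every $z\in\Pp$ we have $\inf_{\gamma\in\Gamma}\nu(\gamma,z)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s$ belong to a finite symmetric generating set. Write $x_{\gamma s}=\gamma se$ with $\nu(\gamma s,e)=1$. Then
\[\nu(\gamma,se)\geq\frac{\|\gamma s\|}{\|\gamma\|\|s\|}\geq\frac{1}{\|s\|\|s^{-1}\|}.\]
By \eqref{attract} there is a constant $K$ with $d(x_{\gamma s},x_\gamma)\leq K\delta(\gamma)$ for all $\gamma$ and $s$.

Fix an integer $R\geq0$, and let $\gamma$ have word length at least $R$. Among the prefixes of length at least $R$ of a shortest word for $\gamma$, let $\beta$ maximize $\delta$. The ultrametric inequality gives $d(x_\gamma,x_\beta)\leq K\delta(\beta)$. Moreover, $\delta(\beta)$ is at least the minimum of $\delta$ on the sphere of radius $R$, so $\beta$ lies in a finite set depending only on $R$. Hence $\Theta(\Gamma)$ is covered by the closed balls $B(x_\beta,K\delta(\beta))$ with $\beta$ of length at least $R$. Their total radius tends to 0 as $R\to\infty$, proving (1).

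Transposition preserves $\delta$, so (1) applies to $\Gamma^t$. The point $x_{\gamma^t}$ is represented by a row $\phi_\gamma$ of $\gamma$ with $\|\phi_\gamma\|=\|\gamma\|$, and therefore
\[\nu(\gamma,[v])\geq\frac{|\phi_\gamma(v)|}{\|\phi_\gamma\|\|v\|}.\]
If the infimum in (2) vanishes, it follows that $z$ lies on a line $\ker\phi$ with $[\phi]\in\Theta(\Gamma^t)$. These lines sweep out a null set.
\end{proof}

\subsection{Stable points}
New generators must have their fixed points near $M$, and the orbits of these points must stay in $W$. The following notion ensures that there is room for them.

\begin{definition}
Let $M\subset\Pp$ be compact and invariant under a group $\Gamma$. A point $z\in M$ is \textit{stable} for $(\Gamma,M)$ if, for every neighborhood $O$ of $M$, the set $\{z'\in\Pp:\Gamma z'\subset O\}$ is a neighborhood of $z$.
\end{definition}

The set of stable points is $\Gamma$-invariant. The saddle point of a diagonal element is not stable for the set of its three fixed points, because nearby orbits escape along the invariant lines. We repair this by enlarging the set.

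\begin{lemma}\label{saddle}
Let $g=\diag(2^{-2i},1,2^{2j})$ with $i,j\geq1$. There is a countable compact $g$-invariant set $T\subset\Pp$ such that $T$ contains the three coordinate points, $T$ lies within distance $2^{-\min(i,j)}$ of them, and the stable points of $(\langle g\rangle,T)$ are dense in $T$.
\end{lemma}
\begin{proof}
Let $T$ be the closure of
\[T_0=\{[2^{ai}:1:2^{bj}]\ :\ a,b\text{ odd integers},\ a+b>0\}.\]
The map $g$ sends $(a,b)$ to $(a-2,b+2)$, so it preserves $T_0$. Since $a$ and $b$ are non-zero and not both negative, each point of $T_0$ is within $2^{-\min(i,j)}$ of a coordinate point. Taking the closure adds the coordinate points and the points $[2^{ai}:1:0]$ and $[0:1:2^{bj}]$ with $a,b$ odd. So $T$ is countable.

A point close to $z\in T_0$ has the form $Dz$, with $D$ diagonal and close to the identity. Its orbit consists of the points $g^kDz=Dg^kz\in DT$, which are uniformly close to $T$. Hence $z$ is stable.
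\end{proof}

\subsection{The inductive step}
Let $\Phi$ and $W$ be as in Example \ref{frame}.

\begin{definition}
A pair $(\Gamma,M)$ is \textit{admissible} if
\begin{itemize}
\item $\Gamma\leq\PGL_3(\Q_2)$ is free and finitely generated, and $\sum_{\gamma\in\Gamma}\delta(\gamma)<\infty$;
\item $M$ is compact, thin and $\Gamma$-invariant, and $\Phi\subset M\subset W$;
\item the stable points of $(\Gamma,M)$ are dense in $M$.
\end{itemize}
\end{definition}

For example, $(\{1\},\Phi)$ is admissible. For any admissible pair we have $x_\gamma\in M$ for all $\gamma\in\Gamma$, since $M$ contains the coordinate points.

\begin{proposition}\label{step}
Let $(\Gamma,M)$ be admissible, let $V_1,V_2,V_3$ be open sets meeting $M$, and let $i,j\geq1$. Then there is an admissible pair $(\Gamma',M')$ with $M\subset M'$ and $\Gamma'=\Gamma*\langle g\rangle$, such that
\begin{enumerate}
\item $g=\diag(2^{-Ni},1,2^{Nj})$ for some $N\geq1$, in a basis representing points $p_l\in V_l\cap M'$, $l=1,2,3$;
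\item the three lines $p_1p_2$, $p_2p_3$, $p_1p_3$ are disjoint from $M$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textit{Step 1: choice of the fixed points.} Each $V_l$ contains a stable point, and $W$ is a neighborhood of $M$. So we may shrink the $V_l$ to non-empty open sets with $\Gamma V_l\subset W$. Almost every triple $(p_1,p_2,p_3)\in V_1\times V_2\times V_3$ has the following properties.
\begin{enumerate}[(a)]
\item The $p_l$ are not collinear, and the union $E$ of the three lines joining them misses $M$.
\item $\inf_{\gamma\in\Gamma}\nu(\gamma,p_l)>0$ for each $l$.
\item $\gamma p_l\notin E$ for each $l$ and each $\gamma\in\Gamma\setminus\{1\}$.
\end{enumerate}
Indeed, (a) holds because $M$ is thin, and (b) is Lemma \ref{thin}. For (c), write $p_l=[v_l]$. If $m\neq n$ and $\gamma$ is not scalar, then $\det(\gamma v_l,v_m,v_n)$ is a non-zero polynomial in $v_1,v_2,v_3$, so its zero set is null. Fix such a triple.

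By (b) and \eqref{attract}, the distance from $\gamma p_l$ to $M$ tends to 0 as $\gamma$ leaves finite subsets of $\Gamma$. With (a) and (c), this yields $c\in(0,1)$ such that $\nu(\gamma,p_l)\geq c$ for all $\gamma$ and $l$, and such that the set
\[C=\{z\in\Pp: d(z,E)\geq c\}\]
contains $M$ and all the points $\gamma p_l$ with $\gamma\neq1$. Since $d$ is an ultrametric, $C$ contains the open ball of radius $c$ around each of its points.

Let $U$ be the union of three open balls around the $p_l$, of radius less than $c^3$ and contained in the $V_l$. Then $U\cap C=\emptyset$ and $\Gamma U\subset W$. For $z$ in the ball around $p_l$ we have $\nu(\gamma,z)=\nu(\gamma,p_l)$, and so $d(\gamma z,\gamma p_l)<c$ by \eqref{lip}. Hence
\begin{equation}\label{ping}
\gamma U\subset C\quad\text{and}\quad\nu(\gamma,\cdot)\geq c\text{ on }U,\qquad\text{for all }\gamma\in\Gamma\setminus\{1\}.
\end{equation}

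\textit{Step 2: choice of the generator.} Let $g=\diag(2^{-Ni},1,2^{Nj})$ in the basis $v_1,v_2,v_3$, with $N$ even. In this basis, all three coordinates of the unit vectors representing points of $C$ are bounded away from $0$ and $\infty$. So there is $\kappa\in(0,c]$, independent of $N$, such that for all large $N$,
\begin{equation}\label{pong}
g^kC\subset U,\quad\nu(g^k,\cdot)\geq\kappa\text{ on }C,\quad\delta(g^k)\leq\kappa^{-1}2^{-N|k|},\qquad\text{for all }k\neq0.
\end{equation}
Let $T$ be the set given by Lemma \ref{saddle} for $g$, in the same basis. We take $N$ so large that, in addition, $T\subset U$ and
\begin{equation}\label{small}
\Big(\kappa^{-3}\sum_{\gamma\in\Gamma\setminus\{1\}}\delta(\gamma)\Big)\Big(\kappa^{-3}\sum_{k\neq0}\delta(g^k)\Big)<1.
\end{equation}

\textit{Step 3: the group.} By \eqref{ping}, \eqref{pong} and the ping-pong lemma, $\Gamma'=\langle\Gamma,g\rangle$ is the free product $\Gamma*\langle g\rangle$. Let $w=s_1\cdots s_r$, $r\geq1$, be a reduced word, with letters alternately in $\Gamma\setminus\{1\}$ and $\langle g\rangle\setminus\{1\}$. Put
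\[(D_w,M_w)=\begin{cases}(U,wT)&\text{if }s_r\in\Gamma,\\(C,wM)&\text{if }s_r\in\langle g\rangle,\end{cases}\qquad\quad\epsilon_w=\kappa^{-3r}\prod_l\delta(s_l).\]
For $z\in D_w$, each number $\nu_l$ in \eqref{product} is at least $\kappa$. Together with \eqref{attract}, this gives
\begin{equation}\label{words}
\delta(w)\leq\epsilon_w,\qquad M_w\subset wD_w\subset B(x_w,\epsilon_w),
\end{equation}
where the ball is closed. By \eqref{small}, the sum of $\epsilon_w$ over all reduced words is a convergent geometric series. In particular $\sum_{\gamma\in\Gamma'}\delta(\gamma)<\infty$.

\textit{Step 4: the invariant set.} Let $M'$ be the closure of
\[\Gamma'(M\cup T)=M\cup T\cup\bigcup_wM_w.\]
It contains the points $p_l$ and $x_w$. By \eqref{ping} and \eqref{pong}, $T$ and every $M_w$ lie in $\Gamma U\subset W$. As $W$ is closed, $M'\subset W$.

The sets $M$, $T$ and $M_w$ are compact and thin. Any other point of $M'$ is a limit of points of $M_{w_n}$ for distinct words $w_n$, so by \eqref{words} it lies in $\Theta(\Gamma')$. By Lemma \ref{thin}, $M'$ is thin.

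It remains to find stable points. Let $O$ be a neighborhood of $M'$. By \eqref{words}, we have $wD_w\subset O$ for all $w$ outside a finite set $F$. The set $O_1=O\cap\bigcap_{w\in F}w^{-1}O$ is again a neighborhood of $M'$. Every element of $\Gamma'$ has the form $\gamma$ or $w\gamma$, with $\gamma\in\Gamma$ and with $w$ ending in a power of $g$. Hence
\[\Gamma z'\subset O_1\cap C\quad\Longrightarrow\quad\Gamma'z'\subset O.\]
Since $O_1\cap C$ is a neighborhood of $M$, every stable point of $(\Gamma,M)$ is stable for $(\Gamma',M')$. In the same way, $\langle g\rangle z'\subset O_1\cap U$ implies $\Gamma'z'\subset O$, so every stable point of $(\langle g\rangle,T)$ is stable for $(\Gamma',M')$. The $\Gamma'$-translates of these points are stable, and they are dense in $M'$.
\end{proof}

\section{A membrane without rank-1 isometries}
We now iterate Proposition \ref{step}.

\begin{proof}[Proof of Theorem \ref{main1}]
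List all tuples $(V_1,V_2,V_3,i,j)$, with the $V_l$ balls in $\Pp$ and $i,j\geq1$ integers, so that each occurs infinitely often. Start with $(\Gamma_0,M_0)=(\{1\},\Phi)$. If the three balls of the $n$-th tuple meet $M_n$, obtain $(\Gamma_{n+1},M_{n+1})$ from Proposition \ref{step}. Otherwise leave the pair unchanged. Put
\[\Gamma=\bigcup_n\Gamma_n,\qquad M=\overline{\bigcup_nM_n},\qquad X=X(M).\]
Then $\Gamma$ is free and preserves $M$, and $\Phi\subset M\subset W$. The assertions about $X$ preceding (2) follow from Lemma \ref{links}, Proposition \ref{cat0} and Example \ref{frame}.

Since $\delta=1$ on the open subgroup $\PGL_3(\Z_2)$, each $\Gamma_n$ meets it in a finite set and is therefore discrete. Vertex stabilizers in $\PGL_3(\Q_2)$ are compact and $\Gamma_n$ is torsion-free, so $\Gamma_n$ acts freely on the vertices of $\Delta$. Hence so does $\Gamma$. As $X$ is locally finite and $\Gamma$ is torsion-free, the action on $X$ is properly discontinuous and free.

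An open set which meets $M$ meets $M_n$ for all large $n$. So the hypothesis of Lemma \ref{full} holds, and $\Lambda(\Gamma)=\partial X$. Part (3) now follows from Lemmas \ref{points} and \ref{obstruction}.

Finally, suppose that some $\zeta\in\partial X$ has a finite orbit. Take two of the generators produced by Proposition \ref{step}, and let $g,h$ be matrices representing non-trivial powers of them which fix $\zeta$. Each of $g,h$ has three distinct eigenvalues, so its invariant points and lines in $\Pp$ are the vertices and sides of its triangle of fixed points. By Proposition \ref{step}(2), the sides of the later triangle miss the vertices of the earlier one. Thus $g$ and $h$ have no common invariant point or line.

On the other hand, $g$ and $h$ have bounded displacement along a ray to $\zeta$. So there is a sequence of distinct vertices $[L_n]$ which they move a bounded distance in $\Delta$. Comparing determinants, we find $R$ such that $gL_n$ and $hL_n$ lie in $2^{-R}L_n$ for all $n$. Normalize so that $L_n\subset\Z_2^3$ and $L_n\not\subset2\Z_2^3$, and pass to a subsequence which converges in the Hausdorff metric to a closed submodule $L_\infty\neq0$. If $L_\infty$ contained $2^m\Z_2^3$, then by Nakayama's lemma so would $L_n$ for large $n$, which is impossible since the $L_n$ are distinct. So $L_\infty$ spans a subspace of dimension 1 or 2. This subspace is invariant under $g$ and $h$, a contradiction.
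\end{proof}

\subsection{Applications to rigidity}
The corollary uses only the statements of the two main theorems.

\begin{proof}[Proof of Corollary \ref{main3}]
In a higher rank symmetric space, a Euclidean building of dimension at least 2, or a geodesically complete non-trivial product, every geodesic lies in a flat plane. Since $X$ has a rank-1 geodesic, it is none of these. Let $Y\subset X$ be non-empty, closed, convex and $\Gamma$-invariant. Then $\partial Y\supset\Lambda(\Gamma)=\partial X$, so $Y$ contains every ray issuing from one of its points. Geodesic completeness gives $Y=X$. Hence the action of Theorem \ref{main1}, which fixes no point of $\overline X$, satisfies neither alternative of Theorem \ref{CS}.
\end{proof}

\section{A finitely generated Riemannian example}
In this last section we prove Theorem \ref{main2}. The manifold is obtained from $\SL_3(\R)/\mathrm{SO}(3)$ by shrinking the metric in the direction of a Busemann function. That such a homogeneous space has rank 1 is consistent with Heber's rank rigidity theorem \cite{Heb93}; we check it directly. The point of the example is that a discrete group on two generators can still have full limit set.

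\subsection{The manifold}
Let $Y$ be the symmetric space of positive definite $3\times3$ matrices $Z$ of determinant 1, with the metric $h_0=\tr\big((Z^{-1}dZ)^2\big)$. The affine group $G$ of $\R^2$ acts transitively on $Y$ by isometries: the map $x\mapsto Lx+y$ acts by $Z\mapsto gZg^t$, where
\[g=|\det L|^{-1/3}\begin{pmatrix}L&y\\0&1\end{pmatrix}.\]
The function $b(Z)=\log Z_{33}$ changes by additive constants under $G$. Tangent vectors at the identity are symmetric traceless matrices $V$, and the geodesics through it are $s\mapsto\exp(sV)$. Writing $V'=(V_{13},V_{23})\in\R^2$, we find
\[db(V)=V_{33},\qquad|\nabla b|^2=2/3,\qquad\Hess b(V,V)=|V'|^2.\]
Therefore $h=h_0-db^2$ is a complete $G$-invariant Riemannian metric. Let $X=(Y,h)$.

\begin{lemma}\label{curvature}
$X$ is a Hadamard manifold, and an open dense set of its unit vectors are tangent to rank-1 geodesics.
\end{lemma}
\begin{proof}
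We may identify $X$ with the graph of $b$ in the Lorentzian product $(Y\times\R,h_0-d\tau^2)$. This is a spacelike hypersurface, whose second fundamental form is, up to sign, $(1-|\nabla b|^2)^{-1/2}\Hess b=\sqrt3\Hess b$. The normal is timelike, so the Gauss equation gives, at the identity,
\[R^h(V_1,V_2,V_2,V_1)=-\tfrac14\big\|[V_1,V_2]\big\|^2-3\,|V_1'\wedge V_2'|^2.\]
Here the first term is the curvature of $Y$. By homogeneity, $X$ has non-positive curvature.

Suppose $e_3,V_1e_3,V_1^2e_3$ are linearly independent, which is an open dense condition on $V_1$, and suppose the expression above vanishes. Then $V_2$ commutes with $V_1$, which has a cyclic vector, so $V_2=a_0I+a_1V_1+a_2V_1^2$. Next, $0=V_1'\wedge V_2'=a_2\,V_1'\wedge(V_1^2)'$ forces $a_2=0$, and taking traces gives $a_0=0$. So every plane containing $V_1$ has negative curvature, and the geodesic tangent to $V_1$ cannot bound a flat half-plane.
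\end{proof}

Identify the positive definite $2\times2$ matrices $S$ of determinant 1 with the hyperbolic plane $\Hy^2$, with the metric $\tr\big((S^{-1}dS)^2\big)$ and boundary $\R\Pp^1$. We use coordinates $(x,S,t)\in\R^2\times\Hy^2\times\R$ on $X$, given by
\[Z=e^{-2t/3}\begin{pmatrix}e^tS+xx^t&x\\x^t&1\end{pmatrix}.\]
The affine map with linear part $L$ acts on $x$ in the usual way, sends $S$ to $LSL^t/|\det L|$, and adds $\log|\det L|$ to $t$. The metric is
\begin{equation}\label{metric}
h=\tfrac29\,dt^2+\tr\big((S^{-1}dS)^2\big)+2e^{-t}\,dx^tS^{-1}dx,
\end{equation}
as one checks at $(0,I,0)$, both sides being $G$-invariant.

The \textit{leaf} $X_x=\{x\}\times\Hy^2\times\R$ is the fixed set of the point reflection of $\R^2$ in $x$. So it is convex, and it is isometric to the product of $\Hy^2$ with a line. For $\xi\in\R\Pp^1$ and $\theta\in\R$, let $\zeta(x,\xi,\theta)\in\partial X_x$ be the endpoint of the rays which project to rays ending at $\xi$, and along which $t$ grows at rate $\theta$ with respect to arc length in $\Hy^2$. An affine map $\gamma$ with linear part $L$ satisfies
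\begin{equation}\label{equivariant}
\gamma\,\zeta(x,\xi,\theta)=\zeta(\gamma x,L\xi,\theta).
\end{equation}
Applying this to translations shows that $\zeta$ is continuous.

\begin{lemma}\label{leaves}
The points $\zeta(x,\xi,\theta)$ are dense in $\partial X$.
\end{lemma}
\begin{proof}
They are dense in each $\partial X_x$, so it suffices to approximate the endpoint of a unit speed ray $c$ by boundary points of leaves. Let $\dot c_\perp$ be the component of $\dot c$ normal to the leaves. By \eqref{metric}, the geodesic equation for the coordinate $t$ reads $\frac49\ddot t=-|\dot c_\perp|^2$. Since $\dot t$ is bounded, $|\dot c_\perp|^2$ is integrable. Choose $s_n\to\infty$ with $\dot c_\perp(s_n)\to0$. Let $\eta_n$ be the endpoint of the ray from $c(s_n)$ in the direction of the component of $\dot c(s_n)$ tangent to the leaf. The angle at $c(s_n)$ between $c(0)$ and $\eta_n$ tends to $\pi$. Hence the angle at $c(0)$ between $c(s_n)$ and $\eta_n$ tends to 0, and $\eta_n\to c(\infty)$.
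\end{proof}

\subsection{The group}
Let $\Gamma\leq G$ be generated by
\[\alpha(x)=2ux,\qquad\beta(x)=p-2v(x-p),\qquad\text{where}\quad u=\begin{pmatrix}1&2\\0&1\end{pmatrix},\ v=\begin{pmatrix}1&0\\2&1\end{pmatrix},\ p=\begin{pmatrix}1\\1\end{pmatrix}.\]
The matrices $u,v$ freely generate a subgroup of finite index in $\SL_2(\Z)$. The projection $X\to\Hy^2$ is equivariant, so $\Gamma$ is free on $\alpha,\beta$ and acts freely and properly discontinuously on $X$.

We will only need the elements $\gamma_{n,m}=\alpha^{-n}\beta^m$, with $n,m\geq1$. They are given by
\begin{equation}\label{gamma}
\gamma_{n,m}(x)=\alpha^{-n}(p)+\sigma D(x-p),\qquad\sigma=(-1)^m2^{m-n},\quad D=\begin{pmatrix}1-4nm&-2n\\2m&1\end{pmatrix}.
\end{equation}
Note that $\det D=1$, and that $\alpha^{-n}(p)\to0$ and $D[e_1]\to[e_1]$ as $n\to\infty$.

\begin{lemma}\label{minimal}
Every orbit of $\Gamma$ in $\R^2\times\R\Pp^1$ is dense.
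\end{lemma}
\begin{proof}
Let $F$ be the closure of an orbit. The maps $\alpha^{-n}$ send any point towards $(0,[e_1])$, so this point lies in $F$. Fix a real number $s\neq0$.

First let $k\to\infty$, with $n=m+k$ and $m=(2^k|s|)^{1/2}+O(1)$. Choosing the parity of $m$ suitably, we get $\sigma nm\to s$. Since $Dp=(1-4nm-2n,\,2m+1)$, formula \eqref{gamma} gives $\gamma_{n,m}(0)\to(4s,0)$. As $s$ is arbitrary, $\R e_1\times\{[e_1]\}\subset F$.

Next let $k\to\infty$, with $m=n+k$ and $n=(2^k/|s|)^{1/2}+O(1)$. Choosing the parity of $m$ again, we get $\sigma/(nm)\to s$. The line $\gamma_{n,m}(\R e_1)$ passes through $\gamma_{n,m}(0)$ and has direction $w=-De_1/(4nm)$, which tends to $e_1$. Moreover,
\[\det\big(w,\gamma_{n,m}(0)\big)=o(1)+\frac{\sigma\det(De_1,Dp)}{4nm}=o(1)+\frac{\sigma}{4nm}\longrightarrow\frac s4.\]
So these lines converge to the horizontal line at height $s/4$. It follows that $\R^2\times\{[e_1]\}\subset F$. The orbit of $[e_1]$ under $\langle u,v\rangle$ is dense in $\R\Pp^1$, so $F=\R^2\times\R\Pp^1$.
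\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Part (1) is Lemma \ref{curvature}, and we have seen that the action is free and properly discontinuous. We show that the limit set is full.

Let $nm\geq2$. The matrix $D$ has trace $2-4nm<-2$, so its eigenvalues $\lambda^{\pm1}$ are real and irrational. Taking $|\lambda|>1$, we have $\log|\lambda|=\log(nm)+O(1)$. Since $\sigma$ is rational, 1 is not an eigenvalue of $\sigma D$, so $\gamma_{n,m}$ fixes a point $x\in\R^2$. It therefore preserves the leaf $X_x$. There it acts as a translation of length $2\sqrt2\log|\lambda|$ along a geodesic of $\Hy^2$, combined with a shift of $t$ by $(m-n)\log4$. Its attracting point lies in $\Lambda(\Gamma)$, and has the form $\zeta(x,\xi,\theta_{n,m})$ with
\[\theta_{n,m}=\frac{(m-n)\log4}{2\sqrt2\,\log|\lambda|}.\]
By \eqref{equivariant} and Lemma \ref{minimal}, $\Lambda(\Gamma)$ contains $\zeta(x',\xi',\theta_{n,m})$ for all $x'$ and $\xi'$. Taking $m=n+\lfloor r\log n\rfloor$ with $r\in\R$ and $n\to\infty$ shows that the numbers $\theta_{n,m}$ are dense in $\R$. Hence $\Lambda(\Gamma)$ contains all the points $\zeta(x,\xi,\theta)$, and Lemma \ref{leaves} gives $\Lambda(\Gamma)=\partial X$.

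Finally, the curves on which $x$ and $S$ are constant are geodesics. By \eqref{metric}, they are all asymptotic as $t\to+\infty$, so their common endpoint $\omega$ is fixed by $G$. The closed Tits ball of radius 1 around $\omega$ is then a closed $\Gamma$-invariant set of finite Tits diameter. It has more than one point, because $\omega$ lies in the boundary of a flat plane inside any leaf. Part (3) follows from Lemma \ref{obstruction}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bal85} W.~Ballmann, \textit{Nonpositively curved manifolds of higher rank}, Ann. of Math. \textbf{122} (1985), 597--609.
\bibitem{Bal95} W.~Ballmann, \textit{Lectures on spaces of nonpositive curvature}, DMV Seminar 25, Birkh\"auser, 1995.
\bibitem{BaBr95} W.~Ballmann and M.~Brin, \textit{Orbihedra of nonpositive curvature}, Publ. Math. IH\'ES \textbf{82} (1995), 169--209.
\bibitem{BB08} W.~Ballmann and S.~Buyalo, \textit{Periodic rank one geodesics in Hadamard spaces}, in Geometric and probabilistic structures in dynamics, Contemp. Math. \textbf{469}, Amer. Math. Soc., 2008, 19--27.
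\bibitem{Bre} C.~Bregman, \textit{Isometry groups of CAT(0) cube complexes}, arXiv:1712.04805.
\bibitem{BH99} M.~Bridson and A.~Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{BS87} K.~Burns and R.~Spatzier, \textit{Manifolds of nonpositive curvature and their buildings}, Publ. Math. IH\'ES \textbf{65} (1987), 35--59.
\bibitem{CS11} P.-E.~Caprace and M.~Sageev, \textit{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. \textbf{21} (2011), 851--891.
\bibitem{DH} S.~Dey and S.~Hurtado, \textit{Remarks on discrete subgroups with full limit sets in higher rank Lie groups}, arXiv:2405.10209.
\bibitem{EL} N.~Early and T.~Lam, \textit{Scaffolds for higher tropical Grassmannians: foundations}, arXiv:2604.25211.
\bibitem{Heb93} J.~Heber, \textit{On the geometric rank of homogeneous spaces of nonpositive curvature}, Invent. Math. \textbf{112} (1993), 151--170.
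\bibitem{Hir19} H.~Hirai, \textit{Uniform semimodular lattices and valuated matroids}, arXiv:1802.08809.
\bibitem{JSY07} M.~Joswig, B.~Sturmfels and J.~Yu, \textit{Affine buildings and tropical convexity}, arXiv:0706.1918.
\bibitem{KT06} S.~Keel and J.~Tevelev, \textit{Geometry of Chow quotients of Grassmannians}, Duke Math. J. \textbf{134} (2006), 259--311.
\bibitem{Ric} R.~Ricks, \textit{A rank rigidity result for CAT(0) spaces with one-dimensional Tits boundaries}, arXiv:1806.00147.
\bibitem{Sta} S.~Stadler, \textit{Rank rigidity for CAT(0) spaces without 3-flats}, arXiv:2212.07100.
\end{thebibliography}

\end{document}
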